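\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\CN}{\mathbb{C}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tA}{\widetilde{\mathcal{A}}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Car}{\operatorname{Car}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{thr}{Theorem}[section]
\newtheorem*{thr*}{Theorem}
\newtheorem{lem}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{prop}[thr]{Proposition}
\newtheorem{stat}[thr]{Statement}
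\theoremstyle{definition}
\newtheorem{defn}[thr]{Definition}

\title{Galois theory of quantized symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Noncommutative deformations of pairs of Kleinian singularities are the simplest finite extensions of quantized symplectic singularities. We describe such extensions in every dimension, without assuming that they respect a filtration. A quantization $\cA$ of a conical symplectic singularity has a finite universal cover. We prove that every subalgebra over which $\cA$ is a finitely generated left and right module is, up to a nonzero conductor, the algebra of invariants of a finite group acting on this cover. We also prove that the cover contains every almost commutative domain that is finite over such a subalgebra. In particular, the subalgebras of finite index in a Weyl algebra correspond bijectively to the finite groups of its automorphisms, and two of them are isomorphic if and only if the groups are conjugate.
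\end{abstract}

\tableofcontents

\section{Introduction}

A conical symplectic singularity is a normal variety $X=\Spec A$ of dimension $2n>0$, where $A=\bigoplus_{i\geq0}A_i$ and $A_0=\CN$, with a Poisson bracket of degree $-d<0$. The bracket must come from a symplectic form on the smooth locus $X^{reg}$ that extends to a regular form on a resolution~\cite{Beauville}. In dimension two these are the Kleinian singularities $\CN^2/G$. Symplectic vector spaces, their finite quotients and nilpotent cones are examples in higher dimension.

Algebras are associative and unital, and the ground field is $\CN$ unless another one is named. We write $\Frac B$ for the skew field of fractions of an Ore domain $B$.

\begin{defn}
A {\it quantization} of $X$ is a filtered algebra $\cA$ such that $[\cA_{\leq i},\cA_{\leq j}]\subset\cA_{\leq i+j-d}$, together with an isomorphism of graded Poisson algebras $\gr\cA\cong A$.
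\end{defn}

Quantizations were classified by Losev~\cite{LosevOrbit}. Among them are the Weyl algebras $\WW_n$, the noncommutative algebras of Crawley-Boevey and Holland~\cite{CBH}, spherical symplectic reflection algebras, and central reductions of semisimple enveloping algebras and of finite W-algebras.

Our starting point is the following result on inclusions.

\begin{thr*}[Klyuev~\cite{Klyuev}]
Let $G_1\triangleleft G_2$ be finite subgroups of $\SL(2,\CN)$. Any filtered deformation $\cA_2\subset\cA_1$ of $\CN[u,v]^{G_2}\subset\CN[u,v]^{G_1}$ is an inclusion of two Crawley-Boevey--Holland algebras with a common parameter. In particular, $G_2/G_1$ acts on $\cA_1$ with invariants $\cA_2$.
\end{thr*}

So a group action appears, although the definition of a deformation does not provide one. We will show that this is a property of the algebras themselves. It holds in all dimensions and for inclusions that have no relation to the filtrations.

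\begin{defn}
An inclusion of algebras $C\subset B$ is {\it finite} if $B$ is finitely generated as a left and as a right $C$-module. In this case we also say that $C$ has {\it finite index} in $B$.
\end{defn}

\begin{defn}
An algebra $B$ is an {\it almost commutative domain} if it admits a filtration, indexed by $\frac1N\mathbb{Z}_{\geq0}$ for some $N$, such that $\gr B$ is a finitely generated commutative domain. A {\it cover} of a quantization $\cA$ is an algebra $\cB\supset\cA$ with a chosen filtration of this kind that induces the given filtration on $\cA$ and makes $\gr\cB$ a finitely generated $A$-module.
\end{defn}

Here is the main theorem.

\begin{thr}
\label{MainThr}
Let $\cA$ be a quantization of a conical symplectic singularity $X$. There exists a cover $\tA$ of $\cA$ with the properties below. For a subalgebra $C\subset\cA$ we denote by $G_C$ the group of all automorphisms of $\tA$ that are identical on $C$.
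\begin{enumerate}
\item The group $G_{\cA}$ is a finite quotient of $\pi_1(X^{reg})$, it preserves the filtration, and $\tA^{G_{\cA}}=\cA$.
\item If $C\subset\cA$ has finite index, then $G_C$ is finite, $\tA^{G_C}=\cA\cap\Frac C$, and $C$ contains a nonzero two-sided ideal of $\tA^{G_C}$. Conversely, if $G\subset\Aut\tA$ is a finite group containing $G_{\cA}$, then $C=\tA^G$ has finite index in $\cA$ and $G_C=G$. When $\cA$ is simple, these two constructions are mutually inverse.
\item If $C\subset\cA$ has finite index and $C\subset B$ is a finite inclusion into an almost commutative domain, then there is an embedding $B\to\tA$ identical on $C$.
\end{enumerate}
\end{thr}

We call $\tA$ the {\it universal cover} of $\cA$. The Weyl algebra is simple and is its own universal cover, so we obtain the following.

\begin{cor}
\label{WeylCor}
\begin{enumerate}
\item The map $G\mapsto\WW_n^G$ is a bijection from finite subgroups of $\Aut\WW_n$ to subalgebras of finite index in $\WW_n$.
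\item Any isomorphism between two such subalgebras extends to an automorphism of $\WW_n$. Hence $\WW_n^G\cong\WW_n^H$ if and only if $G$ and $H$ are conjugate, and $\Aut\WW_n^G=N_{\Aut\WW_n}(G)/G$.
\item Any almost commutative domain that is finite over $\WW_n^G$ is isomorphic over $\WW_n^G$ to $\WW_n^H$ for a subgroup $H\subset G$.
\item Up to an automorphism of $\WW_1$, its subalgebras of finite index are the algebras $\WW_1^G$ with $G\subset\SL(2,\CN)$ finite.
\end{enumerate}
\end{cor}

Nothing similar holds for polynomial algebras: $\CN[x^3+x]\subset\CN[x]$ is not an algebra of invariants. The next corollary says that a finite pair of quantizations can always be made into a filtered pair, in exactly one way.

\begin{cor}
\label{PairCor}
Let $\cA\subset B$ be a finite inclusion of a quantization into an almost commutative domain. Then $B$ has a unique filtration that makes it a cover of $\cA$. If $X=\CN^2/G_2$, then $\gr B$ is a subalgebra of finite codimension in $\CN[u,v]^{G_1}$ for some subgroup $G_1\subset G_2$.
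\end{cor}

\begin{cor}
\label{CommCor}
Let $\cA_1$, $\cA_2$ be quantizations of two conical symplectic singularities. Any isomorphism between a subalgebra of finite index in $\cA_1$ and one in $\cA_2$ extends to an isomorphism $\tA_1\cong\tA_2$. In particular, the algebra $\tA$ and the group $G_{\cA}$ do not depend on the filtration of $\cA$, and $\cA$ is not isomorphic to a proper subalgebra of finite index.
\end{cor}

Earlier results in this direction assume either compatibility with a filtration or a symmetry given in advance. The first kind includes~\cite{Klyuev} and the work of Knop~\cite{Knop}, which is the closest to ours. Generalizing a theorem of Levasseur and Stafford~\cite{LS}, Knop classified the subalgebras $C$ of a ring of differential operators $\mathcal{D}$ such that $\gr\mathcal{D}$ is finite over $\gr C$. This gives Corollary~\ref{WeylCor}(1) under that additional hypothesis. Covers of quantizations are studied through Harish-Chandra bimodules in~\cite{LosevHC,LMBM}. Part (1) of Theorem~\ref{MainThr} concerns only filtered objects and should be regarded as essentially known from~\cite{LosevHC}. The new statements are (2) and (3).

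The second kind includes the theorem of Alev, Hodges and Velez~\cite{AHV} that $\WW_1^G$ determines $G$, and the theorem of Alev and Polo~\cite{AP} that $\WW_n^G\not\cong\WW_n$ for $G\neq1$. Smith~\cite{Smith} and Tikaradze~\cite{Tikaradze} treat the question whether $\WW_n$ can be the fixed ring of a domain. Cuadra, Etingof and Walton~\cite{CEW} prove that finite-dimensional Hopf algebras act on $\WW_n$ through groups.

Our proof uses reduction modulo $p$, and several of its ingredients are borrowed. The Poisson bracket on the center and the return to characteristic zero are used as in~\cite{Tsuchimoto,BKK}. The comparison of the centers of two skew fields follows~\cite{CEW}, and \'etale covers of the center appear in~\cite{Tikaradze}. These ideas give a Galois group acting on a skew field in characteristic $p$. The main difficulty is to show that it preserves an order and comes from characteristic zero. We do this by bounding the degree of a separability idempotent independently of $p$ (Lemma~\ref{TraceLem}).

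The paper is organized as follows. Section~\ref{DefSec} contains general facts about covers and states Proposition~\ref{KeyProp}, which is the main step. In Section~\ref{RedSec} we reduce its data modulo $p$. Sections~\ref{CenterSec} and~\ref{ExtSec} describe the center of a quantization and its extensions. In Section~\ref{SubSec} we treat the smaller algebra of a finite inclusion. In Section~\ref{OverSec} we treat the bigger one and prove Proposition~\ref{KeyProp}. In Section~\ref{MainSec} we deduce the results stated above and give examples showing that their hypotheses are needed.

\section{Degree functions and general properties of covers}
\label{DefSec}

\begin{defn}
A {\it degree function} on a domain $F$ is a map $\deg$ from $F\setminus\{0\}$ to an ordered abelian group such that nonzero scalars have degree $0$, $\deg(ab)=\deg a+\deg b$, $\deg(a+b)\leq\max(\deg a,\deg b)$, and the associated graded ring $\gr F$ is commutative. We put $\deg0=-\infty$ and denote the symbol of $a$ by $\sigma(a)\in\gr F$.
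\end{defn}

A degree function on an Ore domain extends to its skew field of fractions. Conjugate elements of this skew field have the same symbol. If the ground field is algebraically closed, an automorphism of finite order prime to the characteristic that preserves all symbols is trivial, because all its eigenvalues equal $1$.

\begin{stat}
\label{OreStat}
Let $C\subset B$ be a finite inclusion, where $B$ is an almost commutative domain over some field. Then $C$ and $B$ are Ore domains, any element of $\Frac B$ can be written as $c^{-1}b$ with $c\in C$, $b\in B$, and any nonzero ideal of $B$ has nonzero intersection with $C$.
\end{stat}
\begin{proof}
Both domains have finite Gelfand--Kirillov dimension, so they are Ore. The left vector space $(\Frac C)B$ is finite-dimensional. Right multiplication by a nonzero element of $B$ is injective on it, hence bijective. So $(\Frac C)B=\Frac B$. Writing $x^{-1}=c^{-1}b$ for a nonzero $x\in B$ we get $bx=c$.
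\end{proof}

The next lemma is the source of all our bounds.

\begin{lem}
\label{BoundLem}
Suppose that $B=\sum_iCb_i$ is a finite sum, $b\in B$, and $b_ib=\sum_jc_{ij}b_j$ with $c_{ij}\in C$. If $\psi$ is a homomorphism from $B$ to a domain with a degree function, then $\deg\psi(b)\leq\max_{i,j}\deg\psi(c_{ij})$.
\end{lem}
\begin{proof}
Take $i$ with the largest $\deg\psi(b_i)$ and compare degrees in $\psi(b_i)\psi(b)=\sum_j\psi(c_{ij})\psi(b_j)$.
\end{proof}

From now on $\cA$ is a quantization of $X=\Spec A$. For $f\in A$ we put $\xi_f=\{f,\cdot\}$.

\begin{stat}
\label{GeomStat}
\begin{enumerate}
\item $X$ has rational Gorenstein singularities~\cite{Beauville}.
\item The profinite completion of $\pi_1(X^{reg})$ is finite~\cite{Namikawa}.
\item $A$ has no nonzero alternating biderivations of degree at most $-2d$.
\end{enumerate}
\end{stat}
\begin{proof}
Only (3) needs an argument. A homogeneous biderivation of degree at most $-2d$ corresponds to a $2$-form $\beta$ on $X^{reg}$ of degree $j\leq0$. Reflexive forms have a functorial pull-back under all morphisms of klt varieties~\cite{Kebekus}. The pull-back of $\beta$ under the action $\CN\times X\to X$ is regular on $\CN\times X^{reg}$. Its restriction to $\{t\}\times X^{reg}$ is $t^j\beta$ for $t\neq0$ and is zero for $t=0$. Hence $\beta=0$.
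\end{proof}

\begin{lem}
\label{CoverLem}
\begin{enumerate}
\item For any cover $\cB$ the morphism $\Spec\gr\cB\to X$ is \'etale over $X^{reg}$.
\item Any homomorphism $\psi\colon\cB\to\cB'$ of covers that is identical on $\cA$ is injective and preserves degrees.
\item There exists a cover $\tA$ such that any homomorphism from $\tA$ to a cover, identical on $\cA$, is an isomorphism.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $a\in\cA$ with $\ad a\neq0$. Since $\gr\cB$ is finitely generated, the operator $\ad a$ on $\cB$ has some degree $j$ and induces a nonzero derivation of $\gr\cB$ of degree $j$. As $\gr\cB$ is algebraic over $A$, this derivation is nonzero on $A$. So $j=\deg a-d$ and the derivation extends $\xi_{\sigma(a)}$. Hamiltonian fields span the tangent sheaf of $X^{reg}$. Thus over $X^{reg}$ the coherent sheaf of algebras $\gr\cB$ has a connection compatible with the product. It is therefore locally free, and its discriminant is a nonzero flat section of a line bundle, so it has no zeros.

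(2) Choose $b_i\in\cB$ whose symbols generate $\gr\cB$ over $A$. For $b\in\cB$ we can write $b_ib=\sum_ja_{ij}b_j$ with $a_{ij}\in\cA$ and $\deg a_{ij}\leq\deg b+\deg b_i-\deg b_j$. Taking $i$ with the largest $\deg\psi(b_i)-\deg b_i$ we get $\deg\psi(b)\leq\deg b$. The kernel of $\gr\psi$ is an ideal that meets $A$ trivially, so it is zero.

(3) By (1) and Statement~\ref{GeomStat}(2), the rank of $\gr\cB$ over $A$ is bounded. Take a cover $\cB$ of maximal rank. In any chain of covers starting with $\cB$, the associated graded algebras lie in the normalization of $\gr\cB$. This is a Noetherian $A$-module, so the chain stabilizes.
\end{proof}

Sections~\ref{RedSec}--\ref{OverSec} are devoted to the following proposition.

\begin{prop}
\label{KeyProp}
Suppose that $C\subset\cA$ has finite index, $B_1$ is a cover of $\cA$, and $C\subset B_2$ is a finite inclusion into an almost commutative domain. Then there exist a cover $\cB$ of $\cA$, an action of a finite group $G$ on the algebra $\cB$ with $\cB^G=\cA\cap\Frac C$, an embedding $B_1\to\cB$ identical on $\cA$, and an embedding $B_2\to\cB$ identical on $C$.
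\end{prop}

\section{Reduction modulo $p$}
\label{RedSec}

Put $D=\Frac C$ and $E=\Frac\cA$. Let $m$ be the left dimension of $E$ over $D$. Passing to opposite algebras if necessary, we assume that
\begin{equation}
\label{DimEq}
\text{the right dimension of $E$ over $D$ is at most $m$.}
\end{equation}

Let $B$ be any of the algebras $\cA$, $B_1$, $B_2$. The following choices are made for each of them, and we omit $B$ from the notation. Fix a filtration as in the definition and finitely many $a_j\in B$ whose symbols generate $\gr B$. Choose finitely many elements $b_1=1,b_2,\ldots$ that generate $B$ as a left and as a right $C$-module, such that an initial segment of this list is a left $D$-basis of $\Frac B$. The coordinates of all $b_j$ in this basis have a common right denominator $s\in C$. Multiplying the coordinate functions by $s$ on the right we get left $C$-linear maps $\phi_i\colon B\to C$ with
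\begin{equation}
\label{CoordEq}
b=\sum_i\phi_i(b)s^{-1}b_i\quad(b\in B),\qquad\phi_i(b_j)=\delta_{ij}s,
\end{equation}
where $i$ and $j$ run over the basis. In particular, $\phi_1(c)=cs$ for $c\in C$.

Write each $b_ia_j$ as a left $C$-linear combination of the module generators, and each $a_jb_i$ as a right one. Let $\Sigma\subset C$ be the finite set consisting of all these coefficients and of all $\phi_i(b_j)$, for the three algebras $B$. The subalgebra generated by $\Sigma$ has finite index in each $B$ and contains $Cs$. So it has the same skew field $D$, and it is enough to prove Proposition~\ref{KeyProp} for it. We assume from now on that $\Sigma$ generates $C$.

For a finitely generated subring $S\subset\CN$, let $B_S$ be the $S$-subalgebra generated by the $a_j$ and let $C_S$ be the one generated by $\Sigma$. We take $S$ so large that $B_S$ contains $\Sigma$ and all $b_i$, that $\cA_S\subset B_{1,S}$, and that $\gr B_S$ is an $S$-form of $\gr B$ with free graded components. For the last condition it suffices that $S$ contain the coefficients of the commutation relations among the $a_j$ and of lifts of a Gr\"obner basis for $\gr B$. Then
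\[
B_S=\sum_iC_Sb_i=\sum_ib_iC_S,\qquad\phi_i(B_S)\subset C_S.
\]

Since $S$ is countable, there is a sequence of closed points of $\Spec S$, smooth over $\mathbb{Z}$ and with distinct residue characteristics $p$, such that each nonzero element of $S$ vanishes at only finitely many of them. We index these points by $p$. Put $k_p=\overline{\mathbb{F}}_p$ and let $O=W(k_p)$ be the ring of Witt vectors. The point $S\to k_p$ lifts to an {\it injective} homomorphism $S\to O$: send \'etale coordinates to algebraically independent elements with the required residues. Put
\[
B_O=B_S\otimes_SO,\qquad B_p=B_O/pB_O,\qquad A_p=\gr\cA_p.
\]
Let $C_O$ be the $O$-span of $C_S$ in $C_S\otimes_S\Frac O$. It is a subalgebra of each $B_O$, and the $\phi_i$ extend to left $C_O$-linear maps $B_O\to C_O$.

Fix a nonprincipal ultrafilter on our set of primes. The words ``almost all $p$'' refer to this ultrafilter. All assertions in characteristic $p$ below are made for almost all $p$. ``Bounded'' means bounded above by a constant independent of $p$. A star denotes an ultraproduct; for example, $\cA^*$ is the ultraproduct of the $\cA_p$.

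The ultraproduct of the fields $k_p$ is algebraically closed, contains $S$ and has the cardinality of the continuum. We identify it with $\CN$ over $S$. This gives embeddings $B\to B^*$. Since each $(\cA_S)_{\leq i}$ is free of finite rank, {\it the algebra $\cA$ consists of those elements of $\cA^*$ that are represented by sequences of bounded degree.}

\begin{stat}
\label{RedStat}
The algebras $\gr B_p$ are domains. The algebra $A_p$ is normal, its bracket is nondegenerate on the smooth locus, and it has no nonzero alternating biderivations of degree at most $-2d$. It is free, of rank $\rho$ independent of $p$, over a polynomial subalgebra $k_p[y_1,\ldots,y_{2n}]$ with homogeneous $y_i$. Finally, $A_p$ is Frobenius split.
\end{stat}
\begin{proof}
All properties except the last hold in characteristic zero, and hence over a dense open subset of $\Spec S$. The last one holds because rational Gorenstein singularities have $F$-rational Gorenstein, hence Frobenius split, reductions at all closed points of a dense open subset~\cite{Hara,MS}.
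\end{proof}

\begin{lem}
\label{RedLem}
The maps $C_O\to B_p$ have the same kernel for the three algebras $B$. Denote their image by $C_p$, and put $D_p=\Frac C_p$, $E_p=\Frac\cA_p$. Then $b_1,\ldots,b_m$ is a left basis of $E_p$ over $D_p$, the formulas~\eqref{CoordEq} hold for $\cA_p$, and $E\cap D^*=D$ inside $E^*$.
\end{lem}
\begin{proof}
If $c\in C_O\cap pB_O$, then $cs=\phi_1(c)\in pC_O$. The element $s$ is nonzero in each of the three reductions, and they are domains. So $c$ vanishes in all of them.

The first formula in~\eqref{CoordEq} holds in $E\subset E^*$. Hence it holds modulo $p$ for the finitely many module generators, and by linearity for all of $\cA_p$. By Statement~\ref{OreStat} the elements $b_1,\ldots,b_m$ span $E_p$. The second formula shows that they are independent. So they form a basis of $E^*$ over $D^*$ as well as of $E$ over $D\subset D^*$. This gives the last claim.
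\end{proof}

Note that $\cA_p\to B_{1,p}$ is injective, since its kernel meets $C_p$ trivially.

\section{The center of a quantization in characteristic $p$}
\label{CenterSec}

Denote the center of $\cA_p$ by $Z$ and put $K=\Frac Z$. Let $A_p^p\subset A_p$ be the subalgebra of $p$-th powers. The first two propositions of this section are well known for the standard examples; compare also~\cite{BK}. We need them for an arbitrary quantization, so we give proofs.

\begin{prop}
\label{CenterProp}
We have $\gr Z=A_p^p$. More precisely, let $a\in\cA_p$ have degree $i$ and symbol $f$. Then $a^p-b$ is central for some $b$ with $\deg b\leq pi-(p-1)d$, and the class $h$ of $b$ in this degree satisfies $\xi_h=\xi_f^p$.
\end{prop}
\begin{proof}
Since $A_p$ is normal, $\xi_f=0$ if and only if $f\in A_p^p$. This gives $\gr Z\subset A_p^p$.

Let $\Car$ be the Cartier operator on closed $1$-forms on the smooth locus. It divides degrees by $p$ and satisfies
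\begin{equation}
\label{CartierEq}
\Car(f^p\alpha)=f\Car\alpha,\qquad\bigl((\Car\alpha)(\xi)\bigr)^p=\alpha(\xi^p)-\xi^{p-1}(\alpha(\xi)).
\end{equation}
Its kernel consists of locally exact forms. By Frobenius splitting such a form is the differential of an element of $A_p$.

A derivation $\delta$ of $\cA_p$ of degree at most $j$ induces a Poisson derivation $\bar\delta$ of $A_p$ of degree $j$. The formula $\alpha(\xi_g)=\bar\delta(g)$ defines a closed $1$-form of degree $j+d$. For $\bar\delta=\xi_h$ this form is $-\mathrm{d}h$.

We prove the following assertion by induction on $r\geq pd$.
\begin{itemize}
\item[$(P_r)$] For any $f\in A_p$ homogeneous of degree $i$, the element $f^p$ has a lift $z\in(\cA_p)_{\leq pi}$ with $\deg\ad z\leq pi-r$.
\end{itemize}
For $r=pd$ we can take $z=a^p$, since $\ad(a^p)=(\ad a)^p$. Now assume $(P_r)$. We first note a consequence.
\begin{itemize}
\item[$(*)$] If $\deg y<j$ and $\deg\ad y\leq q$, where $q\geq j-r$, then $y=y'+b$ with $\deg y'<j$, $\deg\ad y'<j-r$ and $\deg b\leq q+d$.
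\end{itemize}
Indeed, as long as $\deg y>q+d$, the symbol of $y$ is Poisson central. So it is a $p$-th power, and we can subtract the lift provided by $(P_r)$.

For $f$ and $z$ as in $(P_r)$, let $\alpha_z$ be the form attached to $\ad z$ in degree $pi-r$. Put $\theta(f)=\Car\alpha_z$. Applying $(*)$ to the difference of two lifts we see that $\theta(f)$ does not depend on $z$. Sums and products of lifts are again lifts, so $\theta$ is a $k_p$-linear derivation. It is zero unless $p$ divides $r-d$. In that case $r-d\geq pd$, because $r\geq pd$ and $p>d$. Therefore
\[
\beta(f,g)=\theta(f)(\xi_g)
\]
is a biderivation of $A_p$ of degree at most $-2d$.

Let us show that $\beta$ is alternating. We can assume that $r>pd$. Apply $(*)$ to $y=a^p-z$ with $j=pi$, $q=pi-pd$, and replace $z$ by $z+y'$. Now $z=a^p-b$ with $\deg b\leq pi-(p-1)d$. Since $r>pd$, the class $h$ of $b$ in this degree satisfies $\xi_h=\xi_f^p$. The derivation $\delta=\ad z$ kills $z$, so
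\[
\delta(b)=\delta(a^p)=(\ad a)^{p-1}\delta(a).
\]
Passing to symbols we get $\alpha_z(\xi_f^p)=\xi_f^{p-1}(\alpha_z(\xi_f))$. By~\eqref{CartierEq} this means that $\beta(f,f)=0$. So the symmetric part of $\beta$ vanishes on pairs of elements of equal degree. If $f$ and $g$ are generators of degrees $i,j<p$, we apply this to $f^j$ and $g^i$ and conclude that the symmetric part vanishes on $(f,g)$.

By Statement~\ref{RedStat} we get $\beta=0$, hence $\theta=0$. So $\alpha_z=-\mathrm{d}h'$ with $h'$ of degree $pi-r+d$. Subtracting a lift of $h'$ from $z$ we obtain $(P_{r+1})$.

A derivation of sufficiently negative degree kills the generators of $\cA_p$. So for large $r$ the elements $z$ and $y'$ above are central, and $z+y'=a^p-b$ has the required form.
\end{proof}

Thus $Z$ is a finitely generated normal domain of dimension $2n$. Let $P\subset Z$ be the polynomial algebra generated by central lifts of $y_1^p,\ldots,y_{2n}^p$. Then $Z$ and $\cA_p$ are free filtered $P$-modules of ranks $\rho$ and $\rho p^{2n}$. Hence $[E_p:K]=p^{2n}$ and
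\begin{equation}
\label{ReflEq}
\cA_p=\bigcap_{\qq}\cA_pZ_{\qq},
\end{equation}
where $\qq$ runs over the primes of height one in $Z$.

For $z,w\in Z$ choose lifts $\tilde z,\tilde w\in\cA_O$ and put $\{z,w\}=\frac1p[\tilde z,\tilde w]\bmod p$. This is a Poisson bracket on $Z$.

\begin{prop}
\label{AzumayaProp}
For any prime $\qq\subset Z$ of height one, $\cA_pZ_{\qq}$ is an Azumaya algebra over $Z_{\qq}$, and the bracket on $Z$ is nondegenerate at $\qq$.
\end{prop}
\begin{proof}
Filter $\End_Z\cA_p$ by the degree of operators. Its associated graded algebra embeds into $\End_{A_p^p}A_p$. The symbols of operators from the image of $\cA_p\otimes_Z\cA_p^{op}$ include all multiplications and all Hamiltonian fields. These generate $\End_{A_p^p}A_p$ over the smooth locus. So the cokernel of $\cA_p\otimes_Z\cA_p^{op}\to\End_Z\cA_p$ has support of dimension at most $2n-2$. This proves the first claim.

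For the second, let $z=a^p-b$ be as in Proposition~\ref{CenterProp} and let $w\in Z$ have symbol $g^p$, where $\deg g=j$. Lift $a$, $b$, $w$ to elements of $\cA_O$ of the same degrees. The operator
\[
\Theta=\tfrac1p\bigl((\ad\tilde a)^p-\ad\tilde b\bigr)
\]
preserves $\cA_O$ and has degree at most $p(i-d)$. By the binomial formula, $\ad(\tilde a^p)-(\ad\tilde a)^p$ has the form $p\,\Theta'\circ\ad\tilde a$ for an operator $\Theta'$ on $\cA_O$. Since $[\tilde a,\tilde w]\in p\cA_O$, we get $\{z,w\}=\Theta(w)$.

The class of $\Theta(w)$ in degree $p(i+j-d)$ is $\frac1p(\xi_f^p-\xi_h)(g^p)\bmod p$, computed with lifts to $\gr\cA_O$. Expand $\xi_f^p(g^p)$ by the Leibniz rule and group the terms by cyclic permutations of the $p$ factors. This gives
\[
\xi_f^p(g^p)\equiv p!\,\{f,g\}^p+pg^{p-1}\xi_f^p(g)\pmod{p^2}.
\]
Also $\xi_h(g^p)=pg^{p-1}\xi_h(g)$. So the class in question equals $-\{f,g\}^p$.

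Now take central lifts of the $p$-th powers of generators of $A_p$. Consider the ideal generated by the minors of order $2n$ of their matrix of brackets. Its associated graded ideal contains the $p$-th powers of the corresponding minors for $A_p$, so it has codimension at least two.
\end{proof}

Nonconstant central elements have degree at least $p$. The next lemma uses this to show that elements of bounded degree are nearly invertible in codimension one.

\begin{lem}
\label{DetLem}
Let $T$ be a $q\times q$ matrix over $\cA_p$ that is invertible over $E_p$ and has entries of degree at most $c$. If $p>cq\rho$, then for any prime $\qq\subset Z$ of height one the cokernel of $T$ on $(\cA_pZ_{\qq})^q$ has length less than $p^{2n}$ over $Z_{\qq}$.
\end{lem}
\begin{proof}
We regard $T$ as an injective operator of degree at most $c$ on a free filtered $P$-module of rank $q\rho p^{2n}$. Its determinant has degree at most $cq\rho p^{2n}$. As a polynomial in the generators of $P$ it has degree at most $cq\rho p^{2n-1}$. This bounds its order of vanishing at $\qq\cap P$, which in turn bounds the length.
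\end{proof}

\section{Extensions of the center}
\label{ExtSec}

The following lemma is a variant of a result from~\cite{CEW}.

\begin{lem}
\label{TameLem}
Let $F$ be a skew field of characteristic $p$ with a degree function, finite-dimensional over its center $Z(F)$. Let $F_0\subset F$ be a skew subfield such that the left dimension of $F$ over $F_0$ is less than $p$. Then $Z(F_0)\subset Z(F)$ and $F=F_0\otimes_{Z(F_0)}Z(F)$.
\end{lem}
\begin{proof}
By the double centralizer theorem, the centralizer of $F_0Z(F)$ has dimension less than $p$ over $Z(F)$. Suppose it contains a noncentral element $y$, of degree $q<p$ over $Z(F)$. Adding a central element we can assume that the minimal polynomial of $y$ has no term of degree $q-1$. By Wedderburn's theorem~\cite[(16.9)]{Lam} this polynomial is a product of factors $t-y_i$, where all $y_i$ are conjugate to $y$. Then $\sum y_i=0$, while this sum has symbol $q\sigma(y)\neq0$, a contradiction.

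So the centralizer is $Z(F)$, and $F_0Z(F)=F$. Hence $Z(F_0)\subset Z(F)$. The algebra $F_0\otimes_{Z(F_0)}Z(F)$ is simple, so it maps isomorphically onto $F$.
\end{proof}

Let $R$ be a finitely generated normal domain. We call a finite extension of $\Frac R$ {\it unramified over $R$} if the integral closure of $R$ in it is \'etale over all primes of height one.

\begin{lem}
\label{ExtLem}
Let $K'/K$ be a Galois extension of degree $N<p$.
\begin{enumerate}
\item Any extension of the degree function from $K$ to $K'$ extends to a degree function on $E'=E_p\otimes_KK'$ that agrees with the given one on $E_p$ and takes values in $\frac1N\mathbb{Z}$. In particular, $E'$ is a skew field.
\item If $K'$ is unramified over $Z$, then the extension from $K$ to $K'$ is unique. Hence $\Gal(K'/K)$ preserves the degree function on $E'$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Ramification indices divide $N$, so the degree on $K'$ takes values in $\frac1N\mathbb{Z}$. Choose elements $\epsilon_\alpha\in E_p$ whose symbols form a basis of $\gr E_p$ over $\gr K$. There are $p^{2n}$ of them, so they form a basis of $E_p$ over $K$. For $w_\alpha\in K'$ put
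\[
\deg\sum\epsilon_\alpha w_\alpha=\max(\deg\epsilon_\alpha+\deg w_\alpha).
\]
This defines an algebra filtration with associated graded ring $\gr E_p\otimes_{\gr K}\gr K'$. The two factors are commutative domains of coprime ranks over $\gr K$, so their tensor product is a domain.

(2) Consider the Rees algebra $\mathcal{Z}=\bigoplus_{j\geq0}Z_{\leq j/N}\,t^j$. It is a normal domain of dimension $2n+1$, and $\mathcal{Z}/(t)=\gr Z$. The valuation of $K(t)$ along $t=0$ is
\[
\sum z_jt^j\mapsto\min_j(j-N\deg z_j).
\]
Each extension of $\deg$ to $K'$ defines by the same formula an extension of this valuation to $K'(t)$, and different extensions give different valuations. These have ramification index $1$, and the residue extensions are separable since $N<p$.

Let $\mathcal{Z}'$ be the integral closure of $\mathcal{Z}$ in $K'(t)$. It is a nonnegatively graded normal domain with degree zero part $k_p$. The primes over $(t)$ are conjugate, so they are all unramified. Thus $\mathcal{Z}'$ is \'etale over $\mathcal{Z}$ in codimension one. By purity of the branch locus it is \'etale over all regular points, in particular over the regular points of $\mathcal{Z}/(t)$. Hence $\mathcal{Z}'/(t)$ is regular in codimension one, and distinct irreducible components of its spectrum can only meet in codimension at least two.

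On the other hand, all components pass through the vertex, and the completion of $\mathcal{Z}'$ at the vertex is a domain. By Grothendieck's theorem~\cite[XIII, 2.1]{SGA2}, the zero locus of one element in a complete local domain is connected in codimension one. So there is only one prime over $(t)$.
\end{proof}

\section{The smaller algebra in codimension one}
\label{SubSec}

In this section $a_j$, $b_i$, $\phi_i$ and $s$ are those chosen for $B=\cA$. Let $L$ be the center of $D_p$. By Lemmas~\ref{RedLem} and~\ref{TameLem},
\[
L\subset K,\qquad E_p=D_p\otimes_LK,\qquad[K:L]=m.
\]
Put $R=Z\cap L$. For a prime $\pp\subset R$ we write $Z_{\pp}=ZR_{\pp}$.

Let $K'$ be the Galois closure of $K/L$, $G=\Gal(K'/L)$ and $\Delta=\Gal(K'/K)$. The order of $G$ is bounded. This group acts on the skew field
\[
E'=E_p\otimes_KK'=D_p\otimes_LK'
\]
through the second factor of the last expression.

\begin{prop}
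\label{UnramProp}
$R$ is a finitely generated normal domain with fraction field $L$, the algebra $Z$ is finite over $R$, and $K$ is unramified over $R$.
\end{prop}
\begin{proof}
Let $g\in G$. The space $\cA_p\,g(\cA_p)=\sum_i\cA_p\,g(b_i)$ is a finitely generated $Z$-module containing $Z[g(z)]$ for any $z\in Z$. So $g(Z)$ is integral over $Z$. Hence $G$ preserves the integral closure of $Z$ in $K'$, and $R$ is the ring of invariants of this closure. This gives the first two claims.

Next we show that $L$ is closed under the Poisson bracket. By Posner's theorem $L$ is the fraction field of the center of $C_p$, and this center equals $C_p\cap Z$. Take two of its elements $z,w$ with lifts $\tilde z,\tilde w\in C_O$, and put $x=\frac1p[\tilde z,\tilde w]\in\cA_O$. Since $px\in C_O$, we have $p\phi_1(x)=pxs$. So $xs\in C_O$ and $\{z,w\}\in D_p\cap K=L$.

Let $\qq\subset Z$ be a prime of height one with ramification index $e$ over $R$. Choose \'etale coordinates $x_1,\ldots,x_{2n}\in R$ at $\qq\cap R$ and $x'_1,\ldots,x'_{2n}\in Z$ at $\qq$. Then
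\[
\operatorname{Pf}\{x_i,x_j\}=\det(\partial x_i/\partial x'_j)\cdot\operatorname{Pf}\{x'_i,x'_j\}.
\]
The left side belongs to $L$, so its order at $\qq$ is divisible by $e$. The ramification is tame because $m<p$, so the Jacobian has order $e-1$. The last factor is a unit by Proposition~\ref{AzumayaProp}. Therefore $e=1$.
\end{proof}

It follows that $K'$ is unramified over $Z$. We equip $E'$ with the degree function from Lemma~\ref{ExtLem}. The group $G$ need not preserve it.

\begin{lem}
\label{SymbolLem}
For any $g\in G\setminus\Delta$ there is a generator $a_j$ with $\sigma(g(a_j))\neq\sigma(a_j)$.
\end{lem}
\begin{proof}
Let $g\in G$ preserve the symbols of all $a_j$. These symbols generate $A_p$, so $g$ preserves the symbols of all elements of $\cA_p$, hence of $K$. Then $\deg\circ g$ is an extension of $\deg$ from $K$ to $K'$, so it coincides with $\deg$ on $K'$. Thus $g$ acts on $\gr K'$, and it is identical on $\gr K=(\gr K')^\Delta$. By Galois theory it acts there in the same way as some $\delta\in\Delta$. The element $\delta^{-1}g$ has order less than $p$ and preserves all symbols in $K'$, so $g=\delta$.
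\end{proof}

Consider the trace
\[
\tau=\id\otimes\tr_{K/L}=\sum_{g\in G/\Delta}g\colon E_p\to D_p.
\]
It is a homomorphism of $D_p$-bimodules. We use the same letter for the induced map $E^*\to D^*$. The next lemma says that the trace is defined in characteristic zero.

\begin{lem}
\label{TraceLem}
$\tau(\cA)\subset D$.
\end{lem}
\begin{proof}
We have an isomorphism
\[
E'\otimes_{D_p}E_p\to\prod_{g\in G/\Delta}E',\qquad\lambda\otimes a\mapsto(\lambda g(a))_g.
\]
Denote the components of an element $x$ by $x_g$. Let $e$ be the element with $e_1=1$ and all other components zero. Write $e=\sum_{i=1}^mu_i\otimes b_i$.

We claim that $\deg u_i$ is bounded. We construct a multiple of $e$ by removing the components of $x=1\otimes1$ one at a time. Suppose that $g\notin\Delta$ and $x_g\neq0$. Take a generator $a$ provided by Lemma~\ref{SymbolLem} and replace $x$ by
\[
\lambda x-xa,\qquad\text{where }\lambda=x_g\,g(a)\,x_g^{-1}.
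\]
The new components are $\lambda x_h-x_hh(a)$. So the component at $g$ becomes zero, and zero components remain zero. We have $\sigma(\lambda)=\sigma(g(a))\neq\sigma(a)$. Hence there is no cancellation of leading terms in $\lambda x_1-x_1a$, and the degree of $x_1$ does not decrease. Also $\deg\lambda=\deg g(a)$ is bounded by Lemma~\ref{BoundLem}, since $g$ is identical on $C_p$.

After at most $m-1$ steps we get $x=x_1e$ with $\deg x_1\geq0$. By construction $x$ is a sum of terms $\lambda_w\otimes w$, where $w$ is a word of length less than $m$ in the $a_j$ and $\deg\lambda_w$ is bounded. By~\eqref{CoordEq},
\[
u_is=x_1^{-1}\sum_w\lambda_w\phi_i(w).
\]
The $\phi_i(w)$ are reductions of finitely many fixed elements of $C_S$. This proves the claim.

Now let $\pp\subset R$ be a prime of height one. Since $Z_{\pp}$ is \'etale over $R_{\pp}$, the element $e$ is the image of the separability idempotent of this extension:
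\begin{equation}
\label{SepEq}
e=\sum_jw_j\otimes z_j,\qquad w_j\in Z_{\pp},\ z_j\in Z.
\end{equation}
So $u_is=\sum_jw_j\phi_i(z_j)\in\cA_pR_{\pp}$. By~\eqref{ReflEq} we get $u_is\in\cA_p$. These elements have bounded degree, so they define elements of $\cA$. Thus the sequences $u_i$ define elements of $E$.

For any $a\in E_p$ we have
\[
\sum_iu_i\,\tau(b_ia)=\sum_ge_g\,g(a)=a.
\]
The right dimension of $E_p$ over $D_p$ is $m$, so $u_1,\ldots,u_m$ is a right basis of $E^*$ over $D^*$. In particular, these elements are right independent over $D$. By~\eqref{DimEq} they form a right basis of $E$ over $D$. Hence for $a\in\cA$ all coordinates $\tau(b_ia)$ belong to $D$. It remains to recall that $b_1=1$.
\end{proof}

\begin{prop}
\label{SmallProp}
For any prime $\pp\subset R$ of height one, $C_pR_{\pp}$ is an Azumaya algebra over $R_{\pp}$ and $C_pZ_{\pp}=\cA_pR_{\pp}$.
\end{prop}
\begin{proof}
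By Lemma~\ref{TraceLem} there are nonzero $t,t'\in C$ such that $\tau(b_i)t$ and $t'\tau(b_i)$ lie in $C$ for all module generators $b_i$. Represent $t$ and $t'$ by sequences of elements of $C_p$ of bounded degree. Then
\[
\tau(\cA_p)t\subset C_p,\qquad t'\tau(\cA_p)\subset C_p.
\]
By~\eqref{SepEq}, any $a\in\cA_p$ equals $\sum_jw_j\tau(z_ja)$. Hence $\cA_pt$ and $t'\cA_p$ are contained in $C_pZ_{\pp}$. So this subalgebra contains the two-sided ideal of $\cA_pR_{\pp}$ generated by $tt'$.

Suppose that this ideal is proper. Since $\cA_pR_{\pp}$ is Azumaya over $Z_{\pp}$, we get $tt'\in\qq\cA_pZ_{\qq}$ for some $\qq$ over $\pp$. Then the cokernel of $tt'$ on $\cA_pZ_{\qq}$ has length at least $p^{2n}$, which contradicts Lemma~\ref{DetLem}. Note that the bound on $p$ in that lemma does not depend on $\qq$.

So the map $C_pR_{\pp}\otimes_{R_{\pp}}Z_{\pp}\to\cA_pR_{\pp}$ is surjective. It is injective because $E_p=D_p\otimes_LK$. By faithfully flat descent $C_pR_{\pp}$ is Azumaya.
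\end{proof}

\section{The bigger algebra and the Galois closure}
\label{OverSec}

Let $B$ be $B_1$ or $B_2$, and put $F=\Frac B_p$. This skew field has a degree function and has bounded left dimension over $D_p$. Acting on itself from the right, it embeds into a matrix algebra over $L$. So it satisfies a polynomial identity and is finite-dimensional over its center $K_B$. By Lemma~\ref{TameLem},
\[
L\subset K_B,\qquad F=D_p\otimes_LK_B,
\]
and $q=[K_B:L]$ is bounded. For $B=B_1$ the same lemma gives $K\subset K_B$.

\begin{prop}
\label{BigProp}
The field $K_B$ is unramified over $R$. For any prime $\pp\subset R$ of height one we have $B_p\subset C_pY$, where $Y$ is the integral closure of $R_{\pp}$ in $K_B$.
\end{prop}
\begin{proof}
The finite $R_{\pp}$-algebra $B_pR_{\pp}$ contains the Azumaya algebra $C_pR_{\pp}$. So
\[
B_pR_{\pp}=C_pR_{\pp}\otimes_{R_{\pp}}Y,
\]
where $Y$ now denotes the centralizer of $C_p$ in $B_pR_{\pp}$. It is an $R_{\pp}$-order in $K_B$. Let $\Gamma$ be the matrix of the trace form in a basis of $Y$. It is enough to prove that $\det\Gamma$ is a unit: then $Y$ is \'etale over $R_{\pp}$, hence integrally closed.

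Put $\tau_B=\id\otimes\tr_{K_B/L}\colon F\to D_p$. By the decomposition above $\tau_B(B_p)\subset C_pR_{\pp}$ for all $\pp$. So $\tau_B(B_p)\subset\cA_p$ by~\eqref{ReflEq}. Take a Galois extension $K''/L$ of bounded degree containing $K$ and a copy of $K_B$. By Lemma~\ref{ExtLem}(1) the degree function of $E_p$ extends to $D_p\otimes_LK''$. The map $\tau_B$ is a sum of $q$ homomorphisms from $F$ to this skew field, all identical on $C_p$. Hence by Lemma~\ref{BoundLem} the elements $\tau_B(b_ib_j)$ have bounded degree, where $b_i$ are the module generators of $B$.

Among these generators choose a left basis $\beta_1,\ldots,\beta_q$ and a right basis $\beta'_1,\ldots,\beta'_q$ of $F$ over $D_p$. Expanding them in the basis of $Y$ we see that
\[
T=\bigl(\tau_B(\beta_i\beta'_j)\bigr)=M\,\Gamma\,M',
\]
where $M$ and $M'$ are matrices over $C_pR_{\pp}$ that are invertible over $D_p$. The matrix $\Gamma$ is invertible over $L$ since $q<p$. Let $\qq\subset Z$ be a prime over $\pp$. The length of the cokernel of $T$ on $(\cA_pZ_{\qq})^q$ is the sum of the lengths for the three factors. So it is at least $p^{2n}\operatorname{ord}_{\qq}\det\Gamma$. By Lemma~\ref{DetLem} this order is zero.
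\end{proof}

\begin{proof}[Proof of Proposition~\ref{KeyProp}]
We enlarge the field $K'$. Let it now be the Galois closure over $L$ of a compositum of $K_{B_1}\supset K$ and $K_{B_2}$, and define $G$, $\Delta$, $E'$ as before. The degree of $K'/L$ is bounded. By Proposition~\ref{BigProp} the field $K'$ is unramified over $R$, hence over $Z$. So $E'$ has a $\Delta$-invariant degree function.

Let $Z'$ be the integral closure of $R$ in $K'$ and put
\[
\cA'_p=\bigcap_{\pp}C_pZ'R_{\pp}\subset E',
\]
where $\pp$ runs over the primes of height one in $R$. This algebra is $G$-stable. It contains $B_{1,p}$ and $B_{2,p}$ by Proposition~\ref{BigProp}. By Proposition~\ref{SmallProp} and~\eqref{ReflEq},
\[
(\cA'_p)^\Delta=\bigcap_{\pp}C_pZ_{\pp}=\cA_p,\qquad(\cA'_p)^G=\cA_p\cap D_p.
\]
Averaging over $\Delta$ gives $(\gr\cA'_p)^\Delta=A_p$. Taking the product of the $\Delta$-conjugates of a symbol, we see that nonzero elements of $\cA'_p$ have nonnegative degree.

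We can assume that the pair of groups $\Delta\subset G$ does not depend on $p$. Then $G$ acts on the ultraproduct $\cA'^*$. This is a domain with a degree function that takes values in an ultrapower of $\frac1{|\Delta|}\mathbb{Z}$. Let $\cB\subset\cA'^*$ be the subalgebra of elements represented by sequences of bounded degree. It is filtered by $\frac1{|\Delta|}\mathbb{Z}_{\geq0}$, and $\gr\cB$ is a commutative domain.

The group $\Delta$ preserves this filtration, $\cB^\Delta=\cA$ and $(\gr\cB)^\Delta=A$. So $\gr\cB$ lies in the integral closure of $A$ in a finite field extension, and therefore it is a finitely generated $A$-module. Thus $\cB$ is a cover. In particular, it is finite over $C$.

By Lemma~\ref{BoundLem}, any homomorphism from a finite extension of $C$ to $\cA'^*$ that is identical on $C$ takes values in $\cB$. Applying this to $g|_{\cB}$ for $g\in G$ we see that $G$ preserves $\cB$. By Lemma~\ref{RedLem},
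\[
\cB^G=\cA\cap D^*=\cA\cap D.
\]
Applying it to the maps $B_i\to B_i^*\to\cA'^*$ we obtain the required embeddings of $B_1$ and $B_2$.
\end{proof}

\section{Description of all finite inclusions}
\label{MainSec}

\subsection{Main theorem}

We need three classical facts from noncommutative Galois theory, see~\cite{Jacobson,Montgomery}.

\begin{stat}
\label{GaloisStat}
Let $G$ be a finite group of automorphisms of a Noetherian domain $B$ over $\CN$, such that no $g\neq1$ is inner on $F=\Frac B$.
\begin{enumerate}
\item The inclusion $B^G\subset B$ is finite.
\item Any automorphism of $F$ identical on $F^G$ belongs to $G$.
\item If $B$ is simple, then so is $B^G$.
\end{enumerate}
\end{stat}

The hypothesis holds for any finite group of automorphisms of a cover. Indeed, an inner automorphism preserves all symbols, so it is trivial if it has finite order.

\begin{proof}[Proof of Theorem~\ref{MainThr}]
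Let $\tA$ be the cover from Lemma~\ref{CoverLem}(3). Apply Proposition~\ref{KeyProp} with $B_1=\tA$ and $B_2=B$; when no $B$ is given, take $B_2=\cA$. The embedding $\tA\to\cB$ is an isomorphism. This proves (3).

We also obtain a finite group $G\subset\Aut\tA$ with $\tA^G=\cA\cap\Frac C$. By Statement~\ref{OreStat} we have $(\Frac\tA)^G=\Frac C$. So $G=G_C$ by Statement~\ref{GaloisStat}(2).

The algebra $\bar C=\tA^G$ is a direct summand of the $C$-bimodule $\tA$, so it is finitely generated over $C$ on both sides. As $\bar C\subset\Frac C$, there are nonzero $s,s'\in C$ with $\bar Cs\subset C$ and $s'\bar C\subset C$. Then $C$ contains the nonzero ideal $\bar Css'\bar C$. If $\cA$ is simple, then $\tA$ is simple by Statement~\ref{OreStat} and $\bar C$ is simple by Statement~\ref{GaloisStat}(3). In this case $C=\bar C$.

Taking $C=\cA$ we see that $G_{\cA}$ is finite with invariants $\cA$. It preserves the filtration by Lemma~\ref{CoverLem}(2), so it acts faithfully on $\gr\tA$ with invariants $A$. By Lemma~\ref{CoverLem}(1) it is the Galois group of a connected \'etale cover of $X^{reg}$. This proves (1).

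Finally, let $G\supset G_{\cA}$ be any finite group and $C=\tA^G$. Then $\tA$ is finite over $C$ by Statement~\ref{GaloisStat}(1), and so is its direct summand $\cA$. As above, $G_C=G$. This completes the proof of (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{PairCor}]
By Theorem~\ref{MainThr}(3) we can assume that $\cA\subset B\subset\tA$. The induced filtration makes $B$ a cover. It is the only such filtration by Lemma~\ref{CoverLem}(2). If $X=\CN^2/G_2$, then away from the vertex $\Spec\gr B$ is a connected \'etale cover of $(\CN^2\setminus\{0\})/G_2$. So it coincides there with $(\CN^2\setminus\{0\})/G_1$ for a subgroup $G_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CommCor}]
Identify the two subalgebras and denote them by $C$. Theorem~\ref{MainThr}(3) gives embeddings $\tA_1\to\tA_2\to\tA_1$ identical on $C$. Let $\psi$ be their composition. By Lemma~\ref{BoundLem}, for a fixed $b$ the degrees of all $\psi^j(b)$ are bounded. So $\psi$ is locally finite. Being injective, it is bijective, and both embeddings are isomorphisms.

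Suppose now that $\cA_2\subset\cA_1$ is finite and $\cA_2\cong\cA_1$. By what we have proved, the two algebras have a common universal cover, $G_{\cA_1}\subset G_{\cA_2}$, and these groups have the same order. So $\cA_1=\cA_2$ by Theorem~\ref{MainThr}(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{WeylCor}]
Since $\CN^{2n}$ is simply connected, Theorem~\ref{MainThr}(1) shows that $\WW_n$ is its own universal cover. Now (1) follows from Theorem~\ref{MainThr}(2), and (2) follows from Corollary~\ref{CommCor}. For (3) we embed the domain into $\WW_n$ by Theorem~\ref{MainThr}(3) and apply (1). For (4) we use Alev's theorem~\cite{Alev} that any finite subgroup of $\Aut\WW_1$ is conjugate to a subgroup of $\SL(2,\CN)$.
\end{proof}

For $n\geq2$ we do not claim that the finite groups in Corollary~\ref{WeylCor} are conjugate to linear ones. This linearization problem is not addressed here.

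\subsection{Examples}

\paragraph{The conductor.} Suppose that $\cA$ has an ideal $I$ of finite codimension greater than one. For example, $\cA$ can be a central reduction of $U(\mathfrak{sl}_2)$ with a two-dimensional module. Then $C=\CN+I$ has finite index and $\Frac C=\Frac\cA$. So $C\neq\tA^{G_C}=\cA$, and the bijection in Theorem~\ref{MainThr}(2) does not extend to all quantizations.

\paragraph{Finiteness on one side.} Let $\WW_1=\CN\langle x,\partial\rangle$ and $C=\CN+x\WW_1$. Since $a=\partial(xa)-x\partial a$, we have $\WW_1=C+\partial C$. But $C$ is a proper subalgebra with the same skew field of fractions, so it is not an algebra of invariants.

\paragraph{Almost commutativity.} Let $B$ be generated by two copies of $\WW_1$, where the generators of the first copy anticommute with those of the second. It is a domain, since $\gr B$ is a skew polynomial algebra. It is finite over $C=\WW_1^{\pm1}\otimes\WW_1^{\pm1}$, which has finite index in $\WW_2$. However, $B$ does not embed into $\WW_2$, because nonzero elements of $\WW_2$ cannot anticommute. So the hypothesis on $B$ in Theorem~\ref{MainThr}(3) cannot be dropped.

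\end{document}
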